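\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\S{\mathbb{S}}
\def\cW{\mathcal{W}}
\def\cU{\mathcal{U}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\ep{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\numberwithin{equation}{section}

\title[Embedded CAMC surfaces]{Embedded surfaces of constant anisotropic mean curvature with an arbitrary Wulff shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 35J62}
\keywords{Constant anisotropic mean curvature, Wulff shape, annular end, flux, radius estimate, curvature estimate}

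\begin{document}

\begin{abstract}
We consider embedded surfaces in $\R^3$ with constant anisotropic mean curvature $H\neq0$, for an arbitrary smooth elliptic energy. We assume neither symmetry of the energy nor closeness to the area, and show that: (1) up to homothety, the Wulff shape is the only properly embedded such surface with finite topology and at most one end; (2) every properly embedded annular end has non-zero flux, cross sections of bounded diameter, linear area growth and bounded curvature; and (3) every embedded disk lies within distance $C/|H|$ of its boundary. The proofs use a curvature estimate, free of area bounds, at the points where an embedded disk is touched by a ball.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a smooth positive function on $\S^2$, extended to $\R^3$ as a positively homogeneous function of degree one. The anisotropic energy of an oriented surface $\Sigma\subset\R^3$ with unit normal $N$ is $\int_\Sigma F(N)\,dA$. \emph{Our only hypothesis on $F$ is ellipticity}: $D^2F(N)$ is positive definite on $N^\perp$ for all $N\in\S^2$. In particular, $F$ need not be even. Then $F$ is the support function of a smooth, strictly convex body $W$ with the origin in its interior, and $\cW=\partial W$ is the \emph{Wulff shape}.

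The map $\nu=DF(N):\Sigma\to\cW$ is the anisotropic Gauss map. Its differential has real eigenvalues $\lambda_1,\lambda_2$, and $H=\lambda_1+\lambda_2$ is the \emph{anisotropic mean curvature}. With this sign, opposite to that of \cite{GMT}, $\cW$ has $H=2$ for its outer normal. Surfaces of constant anisotropic mean curvature (CAMC) are the equilibria of the energy under a volume constraint. If $H\ne0$, a homothety, possibly of negative ratio, makes $H=2$.

Let $X$ be the position vector of a CAMC surface. Since $d(dX\times\nu)=-HN\,dA$, the vector-valued form
\begin{equation}\label{flux}
\omega=dX\times\Big(\nu-\frac H2X\Big)
\end{equation}
is closed. Its integral along a cycle is the \emph{flux} of the cycle. All fluxes vanish on a disk, and on an annulus they are the integer multiples of one vector.

Closed CAMC surfaces are homothetic to $\cW$ when they are embedded (He-Li-Ma-Ge \cite{HLMG}) or of genus zero (Koiso-Palmer \cite{KP2}). In the non-compact case, Koiso and Palmer \cite{KP} described the rotational examples for rotational energies. G\'alvez, Mira and Tassi \cite{GMT} extended the theorems of Hoffman-Osserman-Schoen and Klotz-Osserman to every elliptic $F$, and Pontuale \cite{Po} studied the ends of stable examples under a pinching condition. We are concerned with three results on which the theory of \emph{embedded} surfaces of constant mean curvature ($F=1$) is built; see \cite{Me,KKS,MT,MT2}.

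\medskip
{\bf Theorem A (Meeks).} \emph{A properly embedded surface of non-zero constant mean curvature and finite topology cannot have exactly one end.}

\medskip
{\bf Theorem B (Korevaar-Kusner-Solomon).} \emph{A properly embedded annular end of non-zero constant mean curvature is asymptotic to a Delaunay surface. In particular, it has non-zero flux, bounded cross sections, linear area growth and bounded curvature.}

\medskip
{\bf Theorem C (Meeks-Tinaglia).} \emph{Each point of an embedded disk of constant mean curvature $H\ne0$ is at distance at most $C/|H|$ from the boundary.}

\medskip
The proofs of Theorems A and B depend on Alexandrov reflection. For this reason, the anisotropic version of Theorem A in \cite{GMT} requires $\cW$ to have three linearly independent planes of symmetry. The proof of Theorem C depends on Colding-Minicozzi theory \cite{CM}, and so on curvature estimates for stable surfaces. The anisotropic versions of those estimates assume area bounds or a pinching condition on $F$; see \cite{CL,DHW}.

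We will prove Theorem A, the second sentence of Theorem B, and Theorem C (for the Euclidean distance) for \emph{every} elliptic $F$. The paper is organized as follows.

Section \ref{sec:2} is analytic. We show that a non-negative supersolution of a uniformly elliptic equation $\dv a(\nabla u)=0$ in a planar disk is touched from below by a cone of controlled slope at some point of \emph{every} path of definite diameter, however long the path is (Theorem \ref{curve}). For the Laplacian this belongs to the theory of the Cauchy integral and analytic capacity; see \cite{Ca,Da,Jo,To}. We follow the scheme of that theory, passing from small Lipschitz graphs to curves of bounded length and then to arbitrary curves, with arguments that do not need linearity.

In Section \ref{sec:3} we apply this to the lower envelope of an embedded surface. For disks, and for any constant $H$ including zero, the outcome is the following (Corollary \ref{touchdisk}), where $\sigma$ is the second fundamental form:
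\begin{quote}
\emph{If an embedded CAMC disk is touched at $p$ by an open ball of radius $r$ disjoint from it, and its boundary is at distance at least $r$ from $p$, then $|\sigma|(p)\le C(F)/r$.}
\end{quote}
This is modelled on the one-sided curvature estimate of Colding and Minicozzi \cite{CM}. Their estimate controls all the sheets near $p$, whereas ours only controls the sheet facing the ball.

In Section \ref{sec:4} we prove that embedded disks and annuli with $H=2$ can be cut along curves of bounded diameter, and we estimate the area of the pieces. The reflection method is replaced here by a local, strict form of the Heintze-Karcher inequality.

Section \ref{sec:5} contains the main results:
\begin{enumerate}
\item \emph{An embedded disk with CAMC $H\neq0$ lies within Euclidean distance $C(F)/|H|$ of its boundary} (Theorem \ref{radius}).
\item \emph{A properly embedded annular end with non-zero CAMC has non-zero flux and bounded curvature. Its intersections with the unit slabs orthogonal to the flux have bounded diameter and bounded area} (Theorem \ref{ends}).
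\item \emph{A properly embedded surface with non-zero CAMC and finite topology is homothetic to $\cW$ or has at least two ends} (Theorem \ref{final}).
\end{enumerate}
We do not prove that the ends converge to periodic surfaces, nor that they stay close to straight lines.

\section{Supersolutions along planar curves}\label{sec:2}

Fix $\Lambda\ge1$. In this section $a=\nabla Q$, where $Q\in C^\infty(\R^2)$ satisfies $\nabla Q(0)=0$ and $\Lambda^{-1}\le D^2Q\le\Lambda$. Constants depend only on $\Lambda$ unless we say otherwise. Put $\mu_u=-\dv a(\nabla u)$. A continuous $H^1$ function $u$ on a disk is \emph{admissible} if $\mu_u\ge-1$ weakly, for some such $a$. Then $\mu_u$ is a signed Radon measure.

We write $D_r(x)$ for planar disks, $D_r=D_r(0)$, and $[g]_{x,r}$ for the mean of $g$ on $D_r(x)$. Extending $\nabla u$ by zero, we set
$$\cE_u(x,r)=\big[\,|\nabla u-[\nabla u]_{x,r}|\,\big]_{x,r},\qquad M_u^\tau(x)=\sup_{r\ge\tau}\,[\,|\nabla u|\,]_{x,r},\qquad M_u=\sup_{\tau>0}M^\tau_u .$$
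Admissible functions satisfy the following standard estimates, for some $\lambda\in(0,1)$, whenever the disks involved lie in the domain:
\begin{align}
[\,|\nabla u|+u/r\,]_{x,r}&\le C\big(u(x)/r+r\big)\quad\text{if $u\ge0$ on $D_{2r}(x)$},\label{e1}\\
\textstyle\inf_{D_{4r/5}(x)}u&\ge[u]_{x,r}-Cr\big([\,|\nabla u|\,]_{x,r}+r\big),\label{e2}\\
|\mu_u|(D_r(x))&\le Cr\big([\,|\nabla u|\,]_{x,2r}+r\big),\label{e3}\\
\cE_u(x,\lambda r)&\le\tfrac12\cE_u(x,r)+C_0\,|\mu_u|(D_r(x))/r.\label{e4}
\end{align}
Indeed, $a(\nabla u)=A(x)\nabla u$ with $A$ uniformly elliptic. So \eqref{e1} follows from the weak Harnack and logarithmic Caccioppoli inequalities, and \eqref{e2} from the local maximum principle and the Sobolev-Poincar\'e inequality \cite[Theorems 8.17, 8.18]{GT}. A cutoff function gives \eqref{e3}. For \eqref{e4}, let $\bar u$ solve $\mu_{\bar u}=0$ in $D_r(x)$ with the boundary values of $u$. Then $[\,|\nabla(u-\bar u)|\,]_{x,r}\le C|\mu_u|(D_r(x))/r$, and De Giorgi's estimate applies to the derivatives of $\bar u$; see \cite{DM}.

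The Poincar\'e inequality on dyadic disks and \eqref{e2} give, if $D_2(x)$ lies in the domain,
\begin{equation}\label{cone}
|u(x)-[u]_{x,r}|\le CrM_u(x),\qquad u(y)\ge u(x)-C(M_u(x)+1)|y-x|
\end{equation}
for $r\le2$ and $|y-x|\le1$. Conversely, if $u(y)\ge u(x)-m|y-x|$ on $D_1(x)$, then \eqref{e1} gives $[\,|\nabla u|\,]_{x,r}\le C(m+1)$ for $r\le1/2$.

We begin with a nonlinear counterpart of Calder\'on's theorem \cite{Ca}. For a Lipschitz function $\varphi$ on $\R$, let $m_\varphi$ be the image of Lebesgue measure under $x\mapsto(x,\varphi(x))$.

\begin{lemma}\label{calderon}
Given $\theta>0$ there are $\delta,C>0$, depending on $\Lambda$ and $\theta$, with the following property. Let $|\varphi|,|\varphi'|\le\delta$, and let $\rho:\R\to[0,\theta]$ vanish outside $[-1,1]$. If $w\in H^1_0(D_8)$ solves $\mu_w=\rho\,m_\varphi-1$, then
$$\int_{-1}^1M_w(x,\varphi(x))^2\,dx\le C.$$
\end{lemma}

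\begin{proof}
The measure $\rho\,m_\varphi$ is the vertical derivative of the bounded function $\rho(x_1)1_{\{x_2>\varphi(x_1)\}}$. Hence $w$ is admissible, $\|w\|_{H^1}\le C$, and $w$ depends continuously in $H^1$ on $\varphi\in C^0$. By Fatou's lemma we may mollify $\varphi$, and so assume that $\varphi''$ is bounded.

As $|\mu_w|(D_r(\cdot))\le Cr$, iteration of \eqref{e4} gives
\begin{equation}\label{bmo}
\cE_w(\cdot,r)\le C\quad\text{on $D_7$, for } r\le1.
\end{equation}
Let $p_r(x)=[\nabla w]_{(x,\varphi(x)),r}$, where $r$ ranges over $1,\frac12,\frac14,\dots$ Note that $r|p_r|\le C$. Take a cutoff $\chi\in C_c^\infty((-3,3)^2)$ equal to $1$ on $[-2,2]^2$, and put $P(x)=\chi(x,0)\sup_r|p_r(x)|$. It suffices to bound $\|P\|_{L^2(\R)}$.

We flatten the graph by the usual mollified change of variables of Dahlberg, Kenig and Stein. Let $\psi\in C_c^\infty(-1,1)$ be even and non-negative, with integral one, and set
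$$\tilde\varphi(x,t)=\int\psi(z)\varphi(x-tz)\,dz,\qquad T(x,t)=(x,t+\tilde\varphi(x,t)),\qquad B=\nabla\tilde\varphi .$$
Then $|B|\le2\delta$. With $U=w\circ T$, $J=1+B_2$ and $b=J\,(DT)^{-1}a\big((DT)^{-\top}\nabla U\big)$, the equation becomes
\begin{equation}\label{flat}
-\dv b=\rho\,m_0-J.
\end{equation}
The field $b$ is a strongly monotone Lipschitz function of $\nabla U$, and is Lipschitz in $B$ with constant $C|\nabla U|$. Write $\Delta_hg(x,t)=g(x+h,t)-g(x,t)$, and
$$\kappa=\int_0^1|\Delta_hB|^2\,\frac{dh}{h^2},\qquad \mathcal I=\iint\kappa\,\chi^2(1+|\nabla U|^2)\,dx\,dt .$$
Since $\varphi''$ is bounded, so is $\kappa$, and $\mathcal I<\infty$. We will prove
\begin{equation}\label{two}
\mathcal I\le C\delta^2(1+\|P\|_2^2),\qquad \|P\|_2^2\le C(1+\mathcal I).
\end{equation}
The lemma then follows by taking $\delta$ small.

\emph{First inequality.} For any interval $I$, the integral of $\kappa$ over $I\times(-|I|,|I|)$ is at most $C\delta^2|I|$. For the part $h>|I|$ this follows from $|B|\le2\delta$. In the part $h\le|I|$ we may replace $\varphi'$ by $g=\varphi'1_{5I}$. Each component of $B(\cdot,t)$ then has Fourier transform $\beta(t\xi)\hat g(\xi)$, with $\beta$ a fixed Schwartz function. So this part is at most a constant times
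$$\iint|\xi|\,|\beta(t\xi)|^2|\hat g(\xi)|^2\,dt\,d\xi\le C\|g\|_2^2\le C\delta^2|I|.$$
Thus $\kappa\,dx\,dt$ is a Carleson measure of norm at most $C\delta^2$ in each half-plane.

Off the graph $\mu_w=-1$. Summing \eqref{e4} over the disks centered at $T(y,t)$ that miss the graph, and using \eqref{bmo}, we obtain $|\nabla w(T(y,t))-p_r(x)|\le C$ whenever $(y,t)\in\operatorname{supp}\chi$, $|y-x|<|t|$ and $r$ is comparable to $|t|$. Also $\chi(y,t)\le\chi(x,0)+Cr$. Hence the non-tangential maximal function of $\chi(1+|\nabla U|)$ is at most $C(1+P)$, and it vanishes for $|x|\geq6$. Carleson's inequality \cite[Chapter II]{St} bounds $\mathcal I$ by $C\delta^2$ times the integral of its square, as required.

\emph{Second inequality.} Apply $\Delta_h$ to \eqref{flat} and test with $\chi^2\Delta_hU$. Use monotonicity, the bound $\|\Delta_hU\|_{L^2(\operatorname{supp}\chi)}\le Ch$, and the trace map $H^1(\R^2)\to H^{1/2}(\R)$. This gives
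$$\iint\chi^2\big(|\Delta_h\nabla U|^2+|\Delta_hb|^2\big)\le C\iint\chi^2|\Delta_hB|^2(1+|\nabla U|^2)+Ch^2+C\|\Delta_h\rho\|_{H^{-1/2}}^2 .$$
Integrate against $dh/h^2$ on $(0,1)$. By Plancherel's theorem the last term contributes at most $C\|\rho\|_2^2$. Writing $\|g\|_*^2=\int_0^\infty\!\int(1+|\xi|)|\hat g(\xi,t)|^2d\xi\,dt$, with the Fourier transform taken in $x$, we get
\begin{equation}\label{half}
\|\chi\nabla U\|_*^2+\|\chi b\|_*^2\le C(1+\mathcal I).
\end{equation}

Suppose that $\partial_tg_1=\partial_xg_2+g_3$ in $\{t>0\}$, and put $A_rg_1=\frac1r\int_0^r\psi_r*g_1(\cdot,t)\,dt$, where $\psi_r=\psi(\cdot/r)/r$. Then
\begin{equation}\label{trace}
\big\|\sup\nolimits_r|A_rg_1|\big\|_2\le C(\|g_1\|_*+\|g_2\|_*+\|g_3\|_2).
\end{equation}
Indeed, the trace $g_0=g_1(\cdot,0)$ satisfies $|\hat g_0|^2\le2\int_0^\infty|\hat g_1|(|\xi||\hat g_2|+|\hat g_3|)\,dt$. So $g_0$, and hence $\sup_r|\psi_r*g_0|$, obeys this bound. Moreover,
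$$|\widehat{A_rg_1}-\hat\psi(r\xi)\hat g_0|^2\le2r|\hat\psi(r\xi)|^2\int_0^\infty\big(\xi^2|\hat g_2|^2+|\hat g_3|^2\big)\,dt ,$$
and $\sum_rr(1+|\xi|)|\hat\psi(r\xi)|^2\le C$. This proves \eqref{trace}.

We apply \eqref{trace} to $(g_1,g_2)=(\chi U_x,\chi U_t)$ and to $(g_1,g_2)=(\chi b_2,-\chi b_1)$. In both cases $\|g_3\|_2\le C$. For $p=p_r(x)$, \eqref{bmo} and $|B|\le2\delta$ show that $A_r(\chi U_x)$ and $A_r(\chi b_2)$ differ from $\chi(x,0)p_1$ and $\chi(x,0)a_2(p)$, respectively, by at most $C+C\delta\chi(x,0)|p|$; here subscripts denote components. By ellipticity, $|p|\le C(|p_1|+|a_2(p)|)$. So, for small $\delta$,
$$P\le C\big(1_{(-3,3)}+\sup\nolimits_r|A_r(\chi U_x)|+\sup\nolimits_r|A_r(\chi b_2)|\big).$$
With \eqref{half} and \eqref{trace}, this completes the proof of \eqref{two}.
\end{proof}

Let $\cU$ be the class of admissible functions on $D_{10}$ with $[\,|\nabla u|\,]_{0,10}\le1$. A \emph{crossing} is a polygonal path in $\overline D_1$ from $0$ to $\partial D_1$.

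\begin{theorem}\label{curve}
There is $C=C(\Lambda)$ such that, for every $u\in\cU$, every crossing contains a point where $M_u\le C$.
\end{theorem}

\begin{proof}
We will use the following rescaling. Let $u\in\cU$, $x_0\in\overline D_1$, $r\le1/2$, $\ep\ge r$ and $p\in\R^2$, with $[\,|\nabla u-p|\,]_{x_0,10r}\le\ep$. Then $\tilde u(z)=(u(x_0+rz)-r\,p\cdot z)/(\ep r)$ belongs to $\cU$, with $\tilde a(q)=(a(p+\ep q)-a(p))/\ep$. For $|z|\le1$ and $\tau>0$,
\begin{equation}\label{resc}
M_u^\tau(x_0+rz)\le\ep M_{\tilde u}^\tau(z)+|p|+4M_u^r(x_0).
\end{equation}
Let $(P_\ell)$ be the statement of the theorem for crossings of length at most $\ell$, with a constant that may depend on $\ell$.

\begin{assertion}\label{as1}
$(P_{1+\delta_0})$ holds for some $\delta_0>0$.
\end{assertion}
\begin{proof}
We will fix $\theta=\theta(\Lambda)$ below. Let $\delta\le1/10$ be given by Lemma \ref{calderon}, and let $\delta_0$ be small in terms of $\delta$. Parametrize the crossing by arc length as $\gamma(s)$, and rotate so that it ends at $e_1$. Then $\int|\gamma'-e_1|^2\le2\delta_0$. The uncentered maximal function of $|\gamma'-e_1|$ is therefore at most $\delta/2$ on a compact set of parameters of measure at least $3/4$. The image of this set is a graph over a compact $I\subset[-1,1]$ with $|I|\ge1/2$. It lies in the graph of some $\varphi:\R\to\R$ with $|\varphi|,|\varphi'|\le\delta$.

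By \eqref{e2} and the Poincar\'e inequality, after adding a constant we have $u\ge0$ on $D_8$ and $\inf_{D_1}u\le C$. In the spirit of Lewy and Stampacchia \cite{LS}, let $w$ minimize the convex functional
$$\int_{D_8}\big(Q(\nabla w)+w\big)-\theta\int_I\min\{w,u\}(x,\varphi(x))\,dx$$
on $H_0^1(D_8)$. Then $\mu_w=\rho\,m_\varphi-1$, where $0\le\rho\le\theta1_I$. Almost everywhere on $I$, $\rho=\theta$ where $w<u$ and $\rho=0$ where $w>u$. Testing with $(w-u)^+$ gives $w\le u$ on $D_8$.

By the maximum principle, $w\ge-C$. Since $\inf_{D_1}w\le C$, \eqref{e1} and \eqref{e3} give $\int\rho\le C_1$, with $C_1$ independent of $\theta$. Take $\theta=4C_1$. Then $w=u$ over a subset of $I$ of measure at least $1/4$. By Lemma \ref{calderon}, $M_w\le C$ at one of these contact points. There, by \eqref{cone}, a cone of bounded slope touches $w$, and hence $u$, from below. By the converse to \eqref{cone}, $M_u\le C$ at that point.
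\end{proof}

\begin{assertion}\label{as2}
$(P_\ell)$ holds for every $\ell$.
\end{assertion}
\begin{proof}
Assume $(P_\ell)$, with $\ell>1$, and let $\Gamma$ be a crossing of length at most $(1+\delta_0/2)\ell$. Divide $\Gamma$ into consecutive arcs, each as long as possible subject to its length being at most $\ell$ times that of its chord. There are finitely many, since each includes the rest of the edge on which it starts. All but the last have length exactly $\ell$ times their chord.

One of these chords, say of length $c$, contains a point $y$ with $M^c_u(y)\le C$. This is clear if the last chord has length at least $\delta_0/2$. Otherwise the chords form a crossing of length at most $1+\delta_0$, and Assertion \ref{as1} applies.

Put $r=c/4$. Cut the corresponding arc where its distance to its initial point first equals $r$, $2r$ and $3r$. One of the four parts has length at most $\ell r$. It starts at a point $x_0$ with $|x_0-y|\le(\ell+1)c$, and reaches $\partial D_r(x_0)$. Thus $M_u^r(x_0)\le C(\ell)$. Rescale with $p=0$ and $\ep=1+M_u^r(x_0)$, and use $(P_\ell)$ and \eqref{resc}. This proves $(P_{(1+\delta_0/2)\ell})$.
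\end{proof}

We now remove the bound on the length. Fix $\tau\in(0,1)$. Let $K_\tau\le100/\tau^2$ be the supremum of $\inf_\Gamma M_u^\tau$ over all $u\in\cU$ and all crossings $\Gamma$. Given $u$ and $\Gamma$, let $t_i=\lambda^i$ for $i\ge0$. For $x\in\Gamma$, let $k(x)$ be the first index such that $\cE_u(x,t_k)\le1/2$ or $t_k\le\tau$. Let $j(x)$ be the last index $j<k(x)$ with
$$|\mu_u|(D_{t_j}(x))>t_j/(8C_0),$$
and put $j(x)=0$ if there is none.

We claim that some $x_0\in\Gamma$ has $M_u^{t_{j(x_0)}}(x_0)\le C$. This is trivial if $j$ vanishes somewhere. Otherwise, choose finitely many disjoint disks $D_{t_{j(x)}}(x)$ whose triples cover $\Gamma$. Their radii add up to at most $8C_0|\mu_u|(D_2)\le C$. So the union of the triples contains a crossing of length at most $C$. By Assertion \ref{as2}, one of the triples contains a point where $M_u\le C$, and we take its center as $x_0$.

Write $j=j(x_0)$ and $k=k(x_0)$. We have $\cE_u(x_0,t_{j+1})\le C$, and \eqref{e4} gives $\cE_u(x_0,t_{i+1})\le\frac12\cE_u(x_0,t_i)+\frac18$ for $j<i<k$. Hence $k-j\le C$, and $M_u^r(x_0)\le C$ for $r=t_k/10$. If $t_k\le\tau$, then $M_u^\tau(x_0)\le C$. If not, rescale with $p=[\nabla u]_{x_0,t_k}$ and $\ep=1/2$. An arc of $\Gamma$ from $x_0$ to $\partial D_r(x_0)$ becomes a crossing, and \eqref{resc} gives $\inf_\Gamma M_u^\tau\le\frac12K_\tau+C$.

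Therefore $K_\tau\le2C$, independently of $\tau$. The sets $\{x\in\Gamma:M_u^\tau(x)\le2C+1\}$ are compact, non-empty and nested, so they have a common point.
\end{proof}

\section{A curvature estimate at exposed points}\label{sec:3}

From now on, constants depend only on $F$ unless we say otherwise. We write $B_r(x)$ for open balls of $\R^3$, and put $d=2\diam W$.

A graph $x_3=u(x_1,x_2)$ has CAMC $H$ for its upward normal if and only if $-\dv\nabla Q(\nabla u)=H$, where $Q(p)=F(-p,1)$. In particular, the strong maximum principle holds for surfaces that have the same $H$ and touch with the same normal. We subtract a linear function from $Q$ and modify it on $\{|p|>3\}$, so that $a=\nabla Q$ is as in Section \ref{sec:2}. The constant $\Lambda$ can be taken independent of the orthonormal coordinates.

\begin{theorem}\label{exposed}
There are $\ep_0,C>0$ such that the following holds, in any orthonormal coordinates. Let $\Omega\subset B_{100}$ be an open set with smooth relative boundary $\Sigma$. Suppose that $\Sigma$ has CAMC $H$, either for the outer normal of $\Omega$ or for the inner one, and that:
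\begin{enumerate}
\item[(i)] $\Omega\supset B_{100}\cap\{x_3<0\}$, $\Sigma\cap B_{\ep_0}\ne\emptyset$ and $|H|\le\ep_0$;
\item[(ii)] all fluxes of $\Sigma$ lie in $\Z f$, where $f=0$ or $|f|\ge1/\ep_0$.
\end{enumerate}
Then $\Sigma$ contains the graph of a function $v$ on $D_{1/4}$ with $\|v\|_{C^3}\le C$, and no point of $\Sigma$ lies below this graph.
\end{theorem}

\begin{proof}
Replacing $N,F,H$ by $-N,F(-\,\cdot),-H$ if necessary, we may assume that $N$ is the outer normal. Let $\ep>0$ be a small constant, and $\ep_0$ much smaller than $\ep$. If $f\ne0$, tilt the vertical axis by an angle at most $\ep/400$ so that $|f_3|>1$. Then lower the origin by $\ep/2$. Now (i) holds in $B_{99}$ with $\ep$ in place of $\ep_0$, and $f_3=0$ or $|f_3|>1$. In these coordinates we will obtain the conclusion on $D_{1/2}$, together with $|v|+|\nabla v|\le C\ep$. This implies the theorem in the original coordinates.

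For $x\in\R^2$ define
\begin{equation}\label{env}
v(x)=\inf\{z+2|x-y|:\ (y,z)\in\Sigma\}.
\end{equation}
This function is non-negative and $2$-Lipschitz, $v(0)\le3\ep$, and no point of $\Sigma$ lies below its graph. For $|x|\le24$ the infimum is attained, at points of $B_{75}$. A minimizer $(y,z)$ satisfies $z=v(y)$, and if $y\ne x$ then $v$ has slope exactly $2$ along the segment from $y$ to $x$.

\begin{assertion}
The distribution $\mu=-\dv a(\nabla v)-H$ is non-negative on $D_{24}$.
\end{assertion}
\begin{proof}
At a minimizer $(y,z)$ for $x$, the surface touches the graph of $v$ from above, so its tangent plane has slope at most $2$. The vertical segment below $(y,z)$ lies in $\Omega$, so $N$ points upwards. By compactness, a neighborhood of uniform size of $(y,z)$ in $\Sigma$ is a graph of slope less than $3$. Its translate by $(x-y,2|x-y|)$ lies above the graph of $v$, by \eqref{env}, and touches it over $x$.

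So $v$ is locally an infimum of solutions of $-\dv a(\nabla u)=H$. It is then a uniform limit of finite minima $v_n$ of solutions, which are $3$-Lipschitz weak supersolutions. The measures $\mu_{v_n}$ are locally bounded. Testing with a cutoff times $v_n-v$ shows that $v_n\to v$ in $H^1_{\rm loc}$, and the assertion follows.
\end{proof}

By \eqref{e1} and \eqref{e3}, applied to $v/\ep$,
\begin{equation}\label{small}
[\,v+|\nabla v|\,]_{0,12}\le C\ep,\qquad\mu(D_2)\le C\ep\le1 .
\end{equation}
Let $O$ be the set of points of $D_{24}$ with a neighborhood over which the graph of $v$ is contained in $\Sigma$. On $O$ the function $v$ is smooth and $\mu=0$. Consider also the compact set
$$P=\{x\in\overline D_2:\ v(y)\ge v(x)-|y-x|\text{ for all }y\in\R^2\}.$$

\begin{assertion}
$P\subset O$, and no component of $\overline D_2\setminus P$ meets both $\overline D_1$ and $\partial D_2$.
\end{assertion}
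\begin{proof}
Let $x\in P$. Every $(y,z)\in\Sigma$ has $z\ge v(x)-|y-x|$, and so
$$z+2|y-x|-v(x)\ge\max\{|y-x|,|z-v(x)|\}.$$
Hence $p=(x,v(x))$ is the only minimizer for $x$, and the minimizers for nearby points $x'$ are close to $p$. As $\Sigma$ is embedded and has slope at most $1$ at $p$, near $p$ it is a single graph of slope less than $2$. So the minimizer for $x'$ is the point of this graph over $x'$. Thus $x\in O$.

If the second claim failed, a polygonal path in $\overline D_2\setminus P$ would join some $x_0\in\partial D_1$ to $\partial D_1(x_0)$. By \eqref{small}, $v(x_0+\cdot)/(C\ep)\in\cU$. Theorem \ref{curve} and \eqref{cone} give a point $x$ of the path with $v(x)\le C\ep$ and $v(y)\ge v(x)-C\ep|y-x|$ for $|y-x|\le1$. Since $v\ge0$, we get $x\in P$ if $C\ep\le1$. This is a contradiction.
\end{proof}

The compact set $Z=\overline D_2\setminus O$ is covered by the components of $\overline D_2\setminus P$, which are relatively open. Let $Z_1$ be the part of $Z$ lying in components that meet $\overline D_1$. Both $Z_1$ and $Z\setminus Z_1$ are compact, and $Z\cap D_1\subset Z_1\subset D_2$. Choose a smooth compact region $V\subset D_2$ that contains $Z_1$ in its interior and misses $Z\setminus Z_1$. Then $\partial V\subset O$ and, with $n$ the outer normal of $V$,
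$$\mu(V)=-\int_{\partial V}\Big(a(\nabla v)+\frac H2x\Big)\cdot n\,ds .$$
The graph of $v$ over $\partial V$ is a cycle in $\Sigma$. By \eqref{flux}, the right side is, up to sign, the third component of its flux. So $\mu(V)\in\Z f_3$, and \eqref{small} forces $\mu(V)=0$.

Therefore $\mu=0$ on $D_1$. Interior estimates and \eqref{small} give $|v|+|\nabla v|\le C\ep$ and $\|v\|_{C^3}\le C$ on $D_{1/2}$. As $|\nabla v|<2$ there, the minimizer for $x\in D_{1/2}$ has $y=x$. Thus the graph of $v$ over $D_{1/2}$ lies in $\Sigma$.
\end{proof}

Small catenoids show that a hypothesis on the flux is needed.

\begin{corollary}\label{touch}
Let $\Sigma$ be a compact embedded surface with CAMC $H$ and fluxes in $\Z f$. Let $p\in\Sigma$ be a boundary point of an open ball of radius $r$ disjoint from $\Sigma$. Assume that $\dist(p,\partial\Sigma)\ge r$, that $|H|r\le1$, and that $f=0$ or $r\le|f|$. Then a neighborhood of $p$ in $\Sigma$ is a graph over the disk of radius $r/C$ of $T_p\Sigma$, on which $|\sigma|\le C/r$.
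\end{corollary}
\begin{proof}
Take $T_p\Sigma$ horizontal, with the ball below it. Let $s=r/C$, with $C$ large, and put the origin at distance $\ep_0s/2$ below $p$. Then the ball contains $B_{100s}\cap\{x_3<0\}$. The component of $\Sigma\cap B_{100s}$ through $p$ divides $B_{100s}$ into two regions. After scaling by $1/s$, Theorem \ref{exposed} applies to it. The resulting graph passes through $p$, since no point of this component lies vertically below $p$.
\end{proof}

The next consequence says that, for a fixed flux, a region with $H=2$ cannot almost contain a copy of $W$ unless its boundary closes up.

\begin{lemma}\label{gap}
For each $f\in\R^3$ there is $\eta=\eta(F,f)>0$ with the following property. Let $\Omega\subset B_d$ be open, with smooth relative boundary $S$. Assume that $S$ has $H=2$ for the outer normal, has fluxes in $\Z f$, and has no compact component. If $t\le1$ and $tW\subset\overline\Omega$ meets $S$, then $t\le1-\eta$.
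\end{lemma}
\begin{proof}
Suppose that there are examples $\Omega_n,S_n$ with $t_n\to1$. After passing to a subsequence, $S_n$ converges locally in the Hausdorff sense. The limit meets $\cW$ in a non-empty closed set $Y$.

Let $y\in Y$, and take the outer normal of $\cW$ at $y$ as vertical direction. Fix $s>0$ small in terms of $F$ and $f$, and let $o$ be the point at distance $\ep_0s/2$ below $y$. For large $n$, the lower half of $B_{100s}(o)$ lies in the interior of $t_nW$. So Theorem \ref{exposed} applies at scale $s$. It gives graphs in $S_n$ over a disk of radius $s/4$, with uniform $C^3$ bounds and with no point of $S_n\cap B_{100s}(o)$ below them. Any limit of these graphs has $H=2$ for the upward normal and lies above $\cW$. It passes through $y$, because $y\in Y$. By the maximum principle it is contained in $\cW$.

Hence $Y$ is open, and $Y=\cW$. Cover $\cW$ by finitely many of the neighborhoods above. For large $n$, each ray from the origin first meets $S_n$ on one of these graphs, and does so transversally. The first intersection points therefore form a compact component of $S_n$, a contradiction.
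\end{proof}

\section{Cuts of bounded diameter and area estimates}\label{sec:4}

In this section, $G$ is a compact connected embedded surface with $H=2$ and $\partial G\neq\emptyset$. We will use the following form of the maximum principle. A translate of $W$ that moves away from $\partial G$ cannot have a first contact with $G$ from the side to which $-N$ points. Otherwise the contact set would be open and closed in the translate of $\cW$, which would then be contained in $G$.

The first lemma is a version of the sliding argument of Meeks \cite{Me}.

\begin{lemma}\label{link}
Let $\Phi:\R^3\to\R^2$ be $2$-Lipschitz. If $\dist(y,\Phi(\partial G))>2d$, then $\Phi(\partial G)$ has winding number zero about $y$.
\end{lemma}
\begin{proof}
We may assume that $\Phi$ is smooth and $y$ is generic. The winding number is the intersection number of $G$ with the curve $\Phi^{-1}(y)$, which is at distance greater than $d$ from $\partial G$. Restrict this curve to a large ball, and close up its arcs along the boundary sphere. If the winding number is not zero, we obtain a loop $\beta$ with $\dist(\beta,\partial G)>d$ and positive intersection number with $G$.

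Consider the infinite cyclic cover of $\R^3\setminus\partial G$ defined by the intersection number with $G$. A lift $\tilde G$ of the interior of $G$ separates it. The bodies $\beta(t)+W$, $t\in\R$, miss $\partial G$, and so lift to a continuous family. They lie on the $-N$ side of $\tilde G$ as $t\to-\infty$, and on the other side as $t\to\infty$. Their first contact with $\tilde G$ contradicts the maximum principle.
\end{proof}

Put $R=120d$. A \emph{cut} is a smooth Jordan curve on the surface whose diameter in $\R^3$ is less than $R$. The next lemma is in the spirit of the passage from filling radius to width in \cite{GL}.

\begin{lemma}\label{cut}
Assume that $G$ has genus zero. Let $h:\R^3\to\R$ be $1$-Lipschitz, with $|h|\ge R$ on $\partial G$. If $h$ has opposite signs on two components $\alpha,\alpha'$ of $\partial G$, then some cut in $G\cap\{|h|<R\}$ separates $\alpha$ from $\alpha'$.
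\end{lemma}
\begin{proof}
We first assume only that $|h|\ge10d$ on $\partial G$. Given a coordinate function $g$, we find a Jordan curve in $\{|h|<10d\}$ that separates $\alpha$ from $\alpha'$ and on which $g$ oscillates by at most $20d$.

Let $\Phi=(h,g)$ and $y_j=(0,7dj)$, $j\in\Z$. A Jordan curve in $G_j=G\cap\{|\Phi-y_j|>2d\}$ bounds a subsurface of $G$, together with some components of $\partial G$. The images of the latter lie in the half-planes $\{\pm h\ge10d\}$. By Lemma \ref{link}, the image of the Jordan curve does not wind around $y_j$. So $\Phi-y_j$ has a continuous real argument on $G_j$.

Extend this argument from $G\cap\{|\Phi-y_j|=3d\}$ to a continuous function $\vartheta_j$ on $G\cap\{|\Phi-y_j|\le3d\}$, and replace $\Phi$ on that set by $y_j+3d(\cos\vartheta_j,\sin\vartheta_j)$. Doing this for all $j$ gives a continuous map $\Phi':G\to\R^2$ that omits the disks $D_{3d}(y_j)$ and satisfies $|\Phi'-\Phi|\le6d$.

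Approximate the first component of $\Phi'$ by a smooth function having $0$ as a regular value. Its zero set separates $\alpha$ from $\alpha'$. As $G$ has genus zero, one of its components does so as well. The image of this component under $\Phi'$ is connected, and so is close to a single one of the segments of length $d$ between consecutive omitted disks. This component is the required curve.

Now suppose that $|h|\ge R$ on $\partial G$. The choice $g=x_1$ gives a curve $\gamma_1$. Repeat the construction on the side of $\gamma_1$ that contains $\alpha'$, with the functions $\dist(\cdot,\gamma_1)-10d$ and $x_2$. This gives a curve $\gamma_2$ within $20d$ of $\gamma_1$. Repeat once more, with $\dist(\cdot,\gamma_2)-10d$ and $x_3$, to get $\gamma_3$. This curve separates $\alpha$ from $\alpha'$ and lies in $\{|h|<50d\}$. The coordinates oscillate on it by at most $100d$, $60d$ and $20d$, so it is a cut.
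\end{proof}

We call $G$ a \emph{piece} if it is a disk or an annulus whose boundary curves are cuts. For an annulus, let $c_1,c_2$ be points on the two boundary curves, and let $f$ be the flux of the second one, with its boundary orientation. For a disk, let $c_1=c_2\in\partial G$ and $f=0$.

\begin{lemma}\label{lower}
If a piece has a point at distance at least $10R$ from its boundary, then its area is at least $c(F,f)>0$.
\end{lemma}
\begin{proof}
Let $r=\min\{\frac12,d,|f|\}$, omitting $|f|$ if $f=0$. Move a ball of radius $r$ from infinity towards that point, keeping its center outside the balls $B_{3R}(c_i)$. Apply Corollary \ref{touch} at the first contact with $G$.
\end{proof}

In the next two proofs we enclose $\partial G$ in one or two balls transverse to $G$, and consider the closure $S$ of a component of the part of $G$ outside them. The exterior of the balls is simply connected. So $S$ divides it into two regions, and we call $\Omega_S$ the bounded one.

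The following bound adapts the use of planar fluxes in \cite{KKS}.

\begin{lemma}\label{upper}
Let $G$ be a piece and $r\ge R$. Let $G'\subset G$ be a connected region with $\diam G'\le r$ and $\dist(G',\partial G)\ge20r$. Then
$$\area(G')\le Cr\big(|f|+(\diam G)^2\big).$$
\end{lemma}
\begin{proof}
Use balls of radius at most $R$ centered at the $c_i$, and let $S\supset G'$. Fix $x\in G'$. A random unit vector $e$ satisfies $|(c_i-x)\cdot e|\le|c_i-x|/10$ with probability $1/10$. So there are orthonormal vectors $e,e'$ such that the slab $\{|(X-x)\cdot e|\le r\}$, and the analogous slab for $e'$, miss the balls.

Let $\nu_\pm=DF(\pm e)$ and $w=\nu_+-\nu_-$. For $N\in\S^2$, let $z$ be the point of the segment $[\nu_-,\nu_+]$ with $(DF(N)-z)\cdot e=0$, and put $k_e(N)=F(N)-N\cdot z$. Then $k_e\geq0$. Moreover $k_e(N)>0$ unless $N=\pm e$, since otherwise $z$ is interior to $W$. By compactness, $k_e+k_{e'}\ge1/C$.

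Let $\gamma$ be the section of $S$ by a generic plane of the first slab. Orient it by $\tau=N\times e/|N\times e|$, so that it is, up to a global sign, the boundary of the section of $\Omega_S$. As $\tau\times(\nu-z)=k_e(N)\,e/|N\times e|$, we have
$$(w\cdot e)\int_\gamma\frac{k_e(N)}{|N\times e|}\,ds=w\cdot\int_\gamma dX\times\nu=w\cdot\int_\gamma(\omega+dX\times X).$$
The cycle $\gamma$ is homologous to a union of boundary curves of $S$, so its flux is $0$ or $\pm f$. Also, $|\int_\gamma dX\times X|$ is twice the area of the section of $\Omega_S$. So the right side is at most $C(|f|+(\diam G)^2)$. Integrate over the slab by the coarea formula, and add the same estimate for $e'$.
\end{proof}

Our main estimate localizes the proof of Alexandrov's theorem by Montiel and Ros \cite{MR}, in its anisotropic form \cite{HLMG}. Lemma \ref{gap} provides a definite gain in it.

\begin{lemma}\label{hk}
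There are $c_f=c(F,f)>0$ and $C=C(F)$ such that every piece satisfies
$$c_f\area(G)\le f\cdot(c_2-c_1)+C|f|+C\area\big(G\cap(B_{7R}(c_1)\cup B_{7R}(c_2))\big).$$
\end{lemma}
\begin{proof}
If $|c_1-c_2|>4R$, use two balls of radius close to $R$ centered at the $c_i$. Otherwise use one ball of radius close to $6R$ centered at $c_1$. Let $\tau$ be the distance to their union. For each $S$, let $S^*=S\cap\{\tau\le4d\}$. Let $f_S$ be the flux of the part of $\partial S$ on the second ball, or $f_S=0$ if there is only one ball. We will prove
\begin{equation}\label{eachS}
2\eta^3\int_SF(N)\le f_S\cdot(c_2-c_1)+C\area(S^*),
\end{equation}
with $\eta$ as in Lemma \ref{gap}. The lemma follows by summing over $S$. Indeed, with two balls $\sum f_S=f$, and with one ball $f\cdot(c_2-c_1)+4R|f|\ge0$.

If $S=S^*$, then $S$ meets only one ball, $f_S=0$, and \eqref{eachS} is trivial. Assume that $S\ne S^*$. Then $N$ points out of $\Omega_S$. Otherwise, moving $x+W$ from infinity to $S$ with $x$ in the connected set $\{\tau>d\}$, we would contradict the maximum principle.

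Let $x\in\Omega_S$ with $\tau(x)>d$, and let $t$ be the largest number with $x+tW\subset\overline\Omega_S$. If $t>1$, take $1<t'<\min\{t,2\}$ and move $x+t'W$ to infinity in the same way. At the first contact with $S$ we get $H\le2/t'<2$. So $t\le1$, and then $t\le1-\eta$ by Lemma \ref{gap}.

If $x+tW$ touches $S$ at $p$, then $x=p-t\nu(p)$, $|x-p|\le d$, and $t\lambda_i(p)\le1$. At such $(p,t)$, the Jacobian of the map $(p,t)\mapsto p-t\nu(p)$ is
$$F(N)(1-t\lambda_1)(1-t\lambda_2)\le F(N)(1-t)^2.$$
Write $S_s$ and $\Omega_s$ for the parts of $S$ and $\Omega_S$ in $\{\tau\ge s\}$. The area formula gives
\begin{equation}\label{vol}
3|\Omega_{2d}|\le(1-\eta^3)\int_SF(N),\qquad|\Omega_{2d}\setminus\Omega_{3d}|\le C\area(S^*).
\end{equation}

For generic $s\in[2d,3d]$, let $\Gamma_i$ and $\Pi_i$ be the parts of $\partial S_s$ and $\partial\Omega_s$ on the sphere of $\{\tau=s\}$ centered at $c_i$. Let $n$ be the outer normal of $\Omega_s$ on $\Pi_i$. We have $d\big(X\cdot(dX\times\nu)\big)=2(F(N)-X\cdot N)\,dA$. So the theorems of Stokes and Gauss give
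$$2\int_{S_s}F(N)-6|\Omega_s|=\sum_i\Big(\int_{\Gamma_i}X\cdot(dX\times\nu)-2\int_{\Pi_i}X\cdot n\Big).$$
The flux of $\Gamma_i$ equals $\int_{\Gamma_i}dX\times\nu-2\int_{\Pi_i}n$, and these fluxes add up to zero. Writing $X=c_i+(X-c_i)$, we see that the right side is at most
$$f_S\cdot(c_2-c_1)+C\sum_i\big(\operatorname{length}(\Gamma_i)+\area(\Pi_i)\big).$$
By \eqref{vol}, the left side is at least $2\eta^3\int_SF(N)-C\area(S^*)$. Average over $s$, using the coarea formula and the second inequality of \eqref{vol}. This gives \eqref{eachS}.
\end{proof}

\section{Radius estimates and properly embedded CAMC surfaces}\label{sec:5}

The idea in this section is that Lemma \ref{hk} makes the area grow exponentially along a long region without flux, while Lemma \ref{upper} only allows polynomial growth.

\begin{theorem}\label{radius}
There is $C=C(F)$ such that every compact embedded disk $\cD$ with CAMC $H\ne0$ satisfies $\dist(q,\partial\cD)\le C/|H|$ for all $q\in\cD$.
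\end{theorem}
\begin{proof}
We may assume that $H=2$. For a cut $\gamma\subset\cD$, let $\cD(\gamma)$ be the disk that it encloses, and let $\varrho(\gamma)$ be the maximum of $\dist(\cdot,\gamma)$ on $\cD(\gamma)$.

\begin{assertion}\label{halve}
There is $L=L(F)$ such that every cut $\gamma$ with $\varrho(\gamma)\ge L$ encloses a cut $\gamma'$ with $\varrho(\gamma')\ge\varrho(\gamma)-L$ and $\area\cD(\gamma')\le\frac12\area\cD(\gamma)$.
\end{assertion}
\begin{proof}
Let $L=20R(n+1)$, with $n$ a large integer. Take $q\in\cD(\gamma)$ at distance $\varrho(\gamma)$ from $\gamma$, and remove a small disk around it. Apply Lemma \ref{cut} with the functions $\dist(\cdot,\gamma)-20Rl$, $l=1,\dots,n$. We get cuts $\gamma_l$ that enclose $q$, so $\varrho(\gamma_l)\ge\varrho(\gamma)-L$. Balls of radius $7R$ centered on different $\gamma_l$ are disjoint, so one of them contains at most $1/n$ of the area of $\cD(\gamma)$. For that $l$, Lemma \ref{hk} with $f=0$ gives $\area\cD(\gamma_l)\le(C/n)\area\cD(\gamma)$.
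\end{proof}

Let $K\ge L+10R$. Iterating Assertion \ref{halve} and using Lemma \ref{lower}, we obtain two facts about any cut $\gamma$ with $\varrho(\gamma)\ge K$. First,
\begin{equation}\label{expo}
\area\cD(\gamma)\ge C^{-1}2^{K/L}.
\end{equation}
Second, $\cD(\gamma)$ contains a cut with $K\le\varrho<K+L$.

Suppose that some cut has $\varrho\ge1000K$. Then there is a cut $\gamma_0$ with $1000K\le\varrho(\gamma_0)\le1001K$. By Lemma \ref{cut}, $\gamma_0$ encloses a cut $\gamma_1$ with $\varrho(\gamma_1)\ge K$, on which $|\dist(\cdot,\gamma_0)-500K|<R$. In $\cD(\gamma_1)$ choose a cut $\gamma_2$ with $K\le\varrho(\gamma_2)\le2K$.

The disk $\cD(\gamma_2)$ has diameter at most $5K$. So it is at distance at least $100K$ from $\gamma_0$ or from $\gamma_1$. Lemma \ref{upper}, applied to $\cD(\gamma_0)$ or $\cD(\gamma_1)$ accordingly, gives $\area\cD(\gamma_2)\le CK^3$. This contradicts \eqref{expo} for a large $K=K(F)$.

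Hence $\varrho<1000K$ for every cut. If $\dist(q,\partial\cD)>1000K+2R$, then Lemma \ref{cut} with the function $|X-q|-1000K-R$ would give a cut enclosing $q$ with $\varrho\ge1000K$. This proves the theorem.
\end{proof}

For disks, the hypothesis $|H|r\le1$ of Corollary \ref{touch} can now be dropped. Indeed, $|H|r\le C$ holds automatically, and we may shrink the ball by a fixed factor.

\begin{corollary}\label{touchdisk}
Let $\cD$ be a compact embedded disk with CAMC $H\in\R$. If $p\in\cD$ is a boundary point of an open ball of radius $r$ disjoint from $\cD$, and $\dist(p,\partial\cD)\ge r$, then $|\sigma|(p)\le C(F)/r$.
\end{corollary}

An \emph{annular end} is a surface $E$ diffeomorphic to $\S^1\times[0,\infty)$. Its flux is that of an essential Jordan curve, oriented as boundary of the compact part of $E$ that it cuts off.

\begin{theorem}\label{ends}
Let $E$ be a properly embedded annular end with $H=2$ and flux $f$. Then $f\ne0$. Moreover, with $e=f/|f|$:
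\begin{enumerate}
\item[(i)] $X\cdot e\to+\infty$ along $E$;
\item[(ii)] the sets $E\cap\{s\le X\cdot e\le s+1\}$, $s\in\R$, have uniformly bounded diameter and area;
\item[(iii)] $E$ has bounded second fundamental form.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $c_f,C$ be the constants of Lemma \ref{hk}. Choose an integer $n\ge10C/c_f$, and put $K=20R(n+1)$. In the rest of the proof, constants may depend on $E$.

\begin{assertion}
There are $K'\geq R$ and a diverging sequence of consecutive, disjoint, essential cuts $\gamma_0,\gamma_1,\dots$ in $E$ such that $\dist(\gamma_k,\gamma_{k+1})>K$, and the annulus $A_k$ between $\gamma_k$ and $\gamma_{k+1}$ has diameter at most $K'$.
\end{assertion}
\begin{proof}
Properness and Lemma \ref{cut} give an essential cut $\gamma_0$. Given $\gamma_k$, let $h=\dist(\cdot,\gamma_k)$. For the same reasons, there are essential cuts beyond $\gamma_k$ on which $K<h<K+2R$. Among these, choose $\gamma_{k+1}$ so that its intrinsic distance to $\gamma_k$ exceeds the infimum by less than $R$.

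Suppose that $q\in A_k$ has $h(q)>K+5R$. By Lemma \ref{cut}, some cut $\gamma'\subset A_k$ with $K+3R<h<K+5R$ separates $q$ from $\gamma_k$. If $\gamma'$ were essential, Lemma \ref{cut} would give an essential cut $\gamma''$ between $\gamma_k$ and $\gamma'$ with $K<h<K+2R$. Every path from $\gamma_k$ to $\gamma_{k+1}$ would cross first $\gamma''$ and then $\gamma'$, which are more than $R$ apart. This contradicts the choice of $\gamma_{k+1}$. So $\gamma'$ bounds a disk containing $q$, and Theorem \ref{radius} bounds $h(q)$.

The sequence diverges because the intrinsic distance from $\gamma_0$ to $\gamma_k$ is at least $kK$.
\end{proof}

Let $a_k=\area(A_k)$ and choose $q_k\in\gamma_k$. By Lemma \ref{lower}, $\inf a_k>0$. We also have
\begin{equation}\label{poly}
a_k\le C(k+1)^2.
\end{equation}
Indeed, $\dist(A_k,\gamma_0)\ge20K'$ for large $k$, by properness. Let $j>k$ be the first index with $\dist(A_k,\gamma_j)\ge20K'$. The piece between $\gamma_0$ and $\gamma_j$ has diameter at most $C(k+1)$, and Lemma \ref{upper} gives \eqref{poly}.

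By Lemma \ref{cut} with the functions $\dist(\cdot,\gamma_k)-20Rl$, each $A_k$ contains $n$ essential cuts such that balls of radius $7R$ centered on different cuts are disjoint. Let $1\le i<j$. In each of $A_{i-1}$ and $A_j$, select one of these cuts whose ball contains at most $1/n$ of the area of $A_{i-1}\cup\dots\cup A_j$. Apply Lemma \ref{hk} to the piece between the two selected cuts. By the choice of $n$,
$$c_f\sum_{k=i}^{j-1}a_k\le f\cdot(q_j-q_i)+C+\frac{c_f}5\sum_{k=i-1}^ja_k,$$
that is,
\begin{equation}\label{sv}
4\sum_{k=i}^{j-1}a_k\le\frac5{c_f}\,f\cdot(q_j-q_i)+C+a_{i-1}+a_j .
\end{equation}

Take $j=i+1$. For a suitable constant $b$, the numbers $x_i=a_i-b$ satisfy $4x_i\le x_{i-1}+x_{i+1}$. If $x_i>\max\{0,x_{i-1}\}$ for some $i$, then $x_{i+m}\ge3^mx_i$ for all $m$, contradicting \eqref{poly}. So the $a_k$ are bounded. As $\inf a_k>0$, \eqref{sv} now gives
\begin{equation}\label{advance}
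j-i\le C\,f\cdot(q_j-q_i)+C\qquad\text{for all }1\le i<j .
\end{equation}
Hence $f\ne0$, and (i) holds. By \eqref{advance}, the indices $k$ for which $A_k$ meets a given slab $\{s\le X\cdot e\le s+1\}$ lie in an interval of bounded length. This proves (ii).

To prove (iii), we first bound the total curvature in slabs by a local Gauss-Bonnet argument, of the kind used in \cite{Il}. Let $\mathcal K$ be the Gaussian curvature. It is the product of $\lambda_1\lambda_2$ and a positive smooth function of $N$, and $\lambda_1+\lambda_2=2$. So $|\sigma|^2\le C'-C\mathcal K$. For large $s$, let $\zeta$ be a cutoff function of $X\cdot e$, equal to $1$ on $[s-1,s+1]$ and supported in $[s-2,s+2]$.

For almost every $t>0$, the compact surface $E_t=\{\zeta^2\ge t\}$ is bounded by planar curves, of curvature $|k|\le|\sigma|/|N\times e|$. Each of them has total curvature at least $2\pi$, and $E_t$ has genus zero. So $-\int_{E_t}\mathcal K\le2\int_{\partial E_t}|k|$. Integrating in $t$,
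$$-\int_E\zeta^2\mathcal K\le4\int_E\zeta\,|\zeta'|\,|\sigma| .$$
With (ii), this bounds $\int_E\zeta^2|\sigma|^2$ independently of $s$.

Suppose that $|\sigma|$ is unbounded. Rescale around points of almost maximal curvature, as in \cite[Section 2]{GMT}. We obtain surfaces $E_m$ through the origin, with $H_m\to0$ and fluxes $|f_m|\to\infty$. They converge as pointed immersions to a complete, connected, non-flat surface $\Sigma_\infty$ with $H=0$ and $\int|\sigma|^2<\infty$. In particular, $\mathcal K\le0$ on $\Sigma_\infty$.

By a theorem of White \cite{Wh}, a complete oriented surface in $\R^3$ with $\mathcal K\le0$ and $\int|\sigma|^2<\infty$ is properly immersed, has finite topology, and has a limit normal at each end. So each end of $\Sigma_\infty$ is a finitely-valued graph over the exterior of a planar disk, with slope tending to zero. A limit of embedded surfaces has no transverse self-intersections, so these planes are parallel. Taking them horizontal, we have $|x_3|=o(|X|)$ on $\Sigma_\infty$.

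Fix a large $r$, and let $o=(0,0,-\ep_0r/2)$. For large $m$, the component of $E_m\cap B_{100r}(o)$ through the origin lies above the horizontal plane through $o$. Theorem \ref{exposed} applies to it at scale $r$. Letting $m\to\infty$, we find in $\Sigma_\infty$ a graph over $D_{r/4}$ with $|\sigma|\le C/r$. For large $r$ the part of $\Sigma_\infty$ over $D_{r/4}$ is connected, so it equals this graph. Letting $r\to\infty$, we see that $\Sigma_\infty$ is flat. This contradiction proves (iii).
\end{proof}

We conclude with the anisotropic version of Theorem A.

\begin{theorem}\label{final}
Let $F$ be any elliptic integrand. Let $\Sigma\subset\R^3$ be a connected, properly embedded surface without boundary, with non-zero CAMC and finite topology. Then either $\Sigma$ is homothetic to $\cW$, or it has at least two ends. In the second case, $\Sigma$ has bounded second fundamental form and linear area growth, and the fluxes of its ends are non-zero vectors that add up to zero.
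\end{theorem}
\begin{proof}
We may assume that $H=2$. If $\Sigma$ is compact, it is homothetic to $\cW$ by the Alexandrov theorem of \cite{HLMG}. Otherwise, it is the union of a compact surface and finitely many annular ends. Their fluxes add up to zero, since $\omega$ is closed, and none of them vanishes, by Theorem \ref{ends}. So there are at least two ends. The remaining claims follow from Theorem \ref{ends}.
\end{proof}

\end{document}
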